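\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\di}{{\mathrm d}}
\newcommand{\area}{{\mathrm{area}}}
\newcommand{\avg}{{\mathrm{avg}}}
\newcommand{\sys}{{\mathrm{sys}}}
\newcommand{\dist}{{\mathrm{dist}}}
\newcommand{\gen}{{\mathfrak g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\title{On a global systolic inequality for closed magnetic geodesics on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
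\maketitle

\begin{abstract}
We prove curvature-free systolic inequalities for all magnetic systems on closed oriented surfaces. For most speeds, there is a contractible closed magnetic geodesic whose length is at most a universal multiple of the average length of Benedetti and Kang, whenever the latter is defined. In the same sense, the inequalities of Croke and Gromov for closed geodesics persist in an arbitrary magnetic field, and that of Loewner in an arbitrary exact one.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we estimate the length of the shortest closed orbit of a charged particle on a surface in terms of the genus, the area and the total magnetic flux alone. Let $M$ be a connected oriented closed surface of genus $\gen$, let $g$ be a Riemannian metric on $M$ with area form $\mu$, and let $f:M\to\R$ be a smooth function. An \textbf{$f$-magnetic geodesic} is a unit-speed solution of
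\[
\nabla_{\dot c}\dot c=-f(c)\,\dot c^\perp,
\]
where $\perp$ is the positive rotation by a right angle. A particle moving with speed $v>0$ in the magnetic field $f\mu$ traces an $(f/v)$-magnetic geodesic. We write $\ell$ for the Riemannian length and define the \textbf{systole at speed $v$} by
\[
\sys(v):=\inf\big\{\ell(c)\ \big|\ c\text{ is a closed $(f/v)$-magnetic geodesic}\big\}\in(0,\infty].
\]
Taking the infimum over contractible curves only, we get a number $\sys_0(v)\geq\sys(v)$. Both functions are lower semi-continuous in $v$, and hence measurable.

For $f=0$, the systole is the length of the shortest closed geodesic, and there is a universal constant $C$ such that
\begin{equation}\label{e:classical}
\sys\leq C\,\frac{\log(\gen+2)}{\sqrt{\gen+1}}\sqrt{\area(M)}.
\end{equation}
This is due to Loewner for the two-torus (see \cite{Pu52}), to Croke for the two-sphere \cite{Cro88}, and to Gromov in higher genus \cite{Gro83,Gro96}. For $f\neq0$, even the finiteness of the systole is a delicate question, which goes back to Arnold and Novikov (see the survey \cite{Gin96}). It is known for all speeds if $f\mu$ is exact \cite{CMP04}, and for almost every speed in general \cite{Con06,Mer10,AB16}, see also \cite{CZ21}. The lengths that come out of these proofs depend on the whole geometry of the pair $(g,f)$.

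The quantity that should take the place of $\sqrt{\area(M)}$ in a magnetic field was found by Benedetti and Kang \cite{BK19}. They consider the \textbf{average}, the \textbf{average curvature} and the \textbf{average length} of $f$:
\[
f_\avg:=\frac{1}{\area(M)}\int_Mf\mu,\qquad K_f:=f_\avg^2+\frac{2\pi\chi(M)}{\area(M)},\qquad \bar\ell(f):=\frac{2\pi}{f_\avg+\sqrt{K_f}}.
\]
Changing the sign of $f$ does not affect $\sys$ and $\sys_0$, so we always assume $f_\avg\geq0$. Then $\bar\ell(f)$ is defined exactly when $M=S^2$, or when $K_f\geq0$ and $f_\avg>0$. It is shown in \cite{BK19} that $\bar\ell(f)$ is a sharp upper bound for the least magnetic length (length plus enclosed flux) of a suitable class of closed $f$-magnetic geodesics. This is a perturbative result: $f$ must be $C^2$-close to a Zoll function, or positive and very large in comparison with its own variation and with the geometry of $g$. Later work covers a class of integrable systems on the two-torus \cite{AB21} and neighbourhoods of Zoll systems in higher dimension \cite{San25}. To our knowledge, no inequality valid for all pairs $(g,f)$ has been established on any surface. The following example shows what form such an inequality can take.

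\begin{rmk}\label{r:model}
Let $g$ have constant curvature $K$, and let $f$ be a constant for which $\bar\ell(f)$ is defined. Then
\[
\sys_0(v)=\frac{2\pi v}{\sqrt{f^2+Kv^2}}\quad\text{for }v\in(0,1),\qquad\qquad \int_0^1\sys_0(v)\,\di v=\bar\ell(f).
\]
In particular, $\sys_0(v)\geq\tfrac12\bar\ell(f)$ for $v\in[\tfrac12,1]$. If $K_f=0$, the systole tends to infinity as $v\to1$. At speed $1$ we find the horocycle flow, which has no closed orbits \cite{Hed36}. Hence, a uniform bound can only hold after discarding a set of speeds of positive measure.
\end{rmk}

\begin{dfn}
Let $\eps\in(0,1)$. A statement holds for \textbf{$\eps$-most speeds} if the set of $v\in(0,1]$ for which it fails has Lebesgue measure at most $\eps$.
\end{dfn}

Since $f$ can be rescaled, the restriction to $v\leq 1$ is only a normalisation. Our first result says that the average length controls the systole of every magnetic system for which it is defined.

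\begin{thm}\label{t:avg}
There exists a universal constant $C>0$ with the following property. Let $(M,g)$ be a connected oriented closed Riemannian surface, and let $f:M\to\R$ be a smooth function for which $\bar\ell(f)$ is defined. Then, for every $\eps\in(0,1)$,
\[
\sys_0(v)\leq C\eps^{-4}\,\bar\ell(f)\qquad\text{for $\eps$-most speeds }v.
\]
\end{thm}

Our second result says that \eqref{e:classical} survives the introduction of a magnetic field, however strong or oscillating.

\begin{thm}\label{t:area}
There exists a universal constant $C>0$ with the following property. Let $(M,g)$ be a connected oriented closed Riemannian surface of genus $\gen$, and let $f:M\to\R$ be a smooth function. If $M=\T^2$, assume that $f_\avg=0$. Then, for every $\eps\in(0,1)$,
\[
\sys(v)\leq C\eps^{-3}\,\frac{\log(\gen+2)}{\sqrt{\gen+1}}\sqrt{\area(M)}\qquad\text{for $\eps$-most speeds }v.
\]
If $M\neq\T^2$, the factor $\eps^{-3}$ can be replaced by $\eps^{-2}$.
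\end{thm}

\begin{rmk}
Every triple $(M,g,f)$ is covered by at least one of the two theorems. For fixed $\eps<\tfrac12$, both are optimal up to the constant. For the first one this follows from Remark \ref{r:model}, and for the second one from the hyperbolic surfaces of Buser and Sarnak \cite{BS94} with $f=0$. A small constant function on a flat torus shows that the assumption $f_\avg=0$ in Theorem \ref{t:area} is needed.
\end{rmk}

\begin{rmk}
The theorems do not contain the sharp local inequality of \cite{BK19}. Our constants are far from optimal, we have no reason to think that the powers of $\eps$ are optimal, and we do not control the turning number of the curves. The theorems also leave open Arnold's question of whether, on the two-sphere, the systole is finite at \emph{every} speed.
\end{rmk}

Taking $f$ constant and $\eps=\tfrac14$ in Theorem \ref{t:avg}, we obtain a statement in Riemannian geometry.

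\begin{cor}
Let $M$ be a Riemannian two-sphere or two-torus, and let $\kappa_0>0$. For some $\kappa\in[\kappa_0,2\kappa_0]$, there is a contractible closed curve in $M$ with constant geodesic curvature $\kappa$ and length at most $C/\kappa$, where $C$ is universal.\qed
\end{cor}

The classical minimax construction is not enough to prove these results. Already for $f=0$, the minimax value for sweepouts of the two-sphere by loops is not bounded in terms of the area \cite[Remark 4.10]{Sab04}. We use instead an alternative based on \emph{traps}, which are short loops having three different winding numbers at three distant points. The model is the figure-eight geodesic on a sphere with three long legs, familiar from \cite{Cro88,CC92,Sab04}. Under the gradient flow of the action, a trap can neither shrink nor drift away. Thus, either there is a short closed orbit, or the loop becomes long and gains flux. In the second case, an iteration argument in the spirit of Bangert \cite{Ban80} turns this gain into a low mountain pass at slightly smaller speeds, to which Struwe's monotonicity method \cite{Str90} applies. If there are no traps, we show that the surface can be divided into discs and annuli with controlled inradius, and these provide a low mountain pass directly. The geometric inputs are theorems of Liokumovich, Nabutovsky and Rotman \cite{LNR15}, of J{\o}rgensen and Lang \cite{JL22}, and of Karam \cite{Kar14}.

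\section{Preliminaries}\label{s:prelim}

From now on, we fix $(M,g,f)$ and $\eps\in(0,1)$. The letter $C$ stands for universal constants, which may change from line to line. By a \textbf{cover} we mean a connected covering surface $X$ of $M$, endowed with the lifts of $g$ and $f$. All loops are rectifiable and are parametrised on $S^1=\R/\Z$. We write concatenation of paths multiplicatively.

\subsection{Homotopies, flux and action}

An \textbf{$L$-homotopy} in a cover $X$ is a continuous map $H:[0,1]\times S^1\to X$ such that all loops $H_s:=H(s,\cdot)$ have length at most $L$. Its \textbf{flux} is the continuous function
\[
\varphi_H(s):=\int_{[0,s]\times S^1}H^*(f\mu).
\]
If $H$ is not smooth, this integral is understood as follows. For $s$ in a small interval, the loops $H_s$ all miss some point of $X$. On the complement of that point $f\mu$ has a primitive $\theta$, and we require $\varphi_H(s)-\int_{H_s}\theta$ to be constant on the interval. Reversing the loops changes the sign of the flux, and a path run back and forth does not contribute to it. We call $H$ a \textbf{sweepout} if $M=S^2$, the loops $H_0$ and $H_1$ are constant, and the induced map $S^2\to M$ has non-zero degree.

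Let $\Lambda M:=H^1(S^1,M)$, with its standard complete Riemannian metric. The function $e(\gamma):=\Vert\dot\gamma\Vert_{L^2}$ is $1$-Lipschitz on $\Lambda M$. It satisfies $e\geq\ell$, with equality for loops of constant speed. On $\{e>0\}$, we consider the closed one-form
\[
\mathfrak a_v:=v\,\di e+\tau,\qquad\tau_\gamma(\xi):=\int_{S^1}f\mu(\xi,\dot\gamma)\,\di t.
\]
Along a path $H$ in $\Lambda M$, a primitive of $\mathfrak a_v$ is given by the \textbf{action} $v\,e(H_s)+\varphi_H(s)$. The zeros of $\mathfrak a_v$ are the closed $(f/v)$-magnetic geodesics, parametrised with constant speed. Moreover, $\mathfrak a_v$ is the free-period action form of \cite{AB16} with energy $v^2/2$, evaluated at the period $e/v$, where its component in the direction of the period vanishes. Therefore, the Palais-Smale theorem \cite[Theorem 2.6]{AB16} takes the following form.

\begin{lem}\label{l:ps}
Let $0<\delta<B$. If $\mathfrak a_v$ has no zeros on the part of a connected component of $\Lambda M$ where $\delta\leq e\leq B$, then its norm is bounded away from zero there.\qed
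\end{lem}

We have two sources of closed orbits. The first one is a quantitative version of the argument in \cite{Str90,Con06,AB16}, which we prove in Appendix \ref{s:appendix}.

\begin{prp}\label{p:mp}
Let $w>0$, and let $H$ be an $L$-homotopy starting at a constant loop. Suppose that $w\ell(H_1)+\varphi_H(1)<0$, or that $H$ is a sweepout with $\varphi_H(1)\leq0$. Then
\[
\int_0^w\sys_0(v)\,\di v\leq\sup_{s\in[0,1]}\big(w\ell(H_s)+\varphi_H(s)\big).
\]
\end{prp}

\begin{cor}\label{c:mp}
Let $w\in(0,1]$, and let $H$ be an $L$-homotopy starting at a constant loop. If $|\varphi_H(1)|>w\ell(H_1)$, or if $H$ is a sweepout, then $\int_0^w\sys_0\leq2L$.
\end{cor}

\begin{proof}
Let $\eta>0$. If $|\varphi_H|$ reaches the value $L+\eta$, we stop $H$ the first time this happens, and the first hypothesis holds for the shortened homotopy. Hence, we can assume that $|\varphi_H|\leq L+\eta$. Reversing the loops if necessary, we also have $\varphi_H(1)\leq0$. Proposition \ref{p:mp} now bounds the integral by $2L+\eta$.
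\end{proof}

The second source is the gradient flow.

\begin{lem}\label{l:descent}
Let $\gamma$ be a loop in a cover with $\ell(\gamma)<R$. Suppose that the $R$-homotopies starting at $\gamma$ have uniformly bounded flux, and that the lengths of their loops are uniformly bounded away from zero. Then, for every $v>0$, at least one of the following statements holds.
\begin{enumerate}[(a)]
\item There is a closed $(f/v)$-magnetic geodesic of length at most $R$ which is freely homotopic to the projection of $\gamma$.
\item There is an $R$-homotopy $G$ starting at $\gamma$ such that
\begin{equation}\label{e:descent}
v\ell(G_s)+\varphi_G(s)\leq v\ell(\gamma)\quad\forall\,s\in[0,1],\qquad\quad\varphi_G(1)\leq v\big(\ell(\gamma)-R\big).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Assume that (a) fails. We reparametrise $\gamma$ with constant speed, follow the flow of $-\mathfrak a_v^\sharp/|\mathfrak a_v|$ starting from its projection, and lift the flow line to the cover. As long as $e\leq R$, we obtain an $R$-homotopy. Thus, $e$ is bounded away from zero and the action is bounded from below. By Lemma \ref{l:ps}, the action decreases at a definite rate. As $\Lambda M$ is complete, the flow line reaches $\{e=R\}$ in finite time. Along it we have $v\,e+\varphi\leq v\ell(\gamma)$, which gives \eqref{e:descent}.
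\end{proof}

The two sources will be combined by means of the next observation.

\begin{lem}\label{l:measure}
Let $F$ be one of the functions $\sys$ and $\sys_0$, and let $B>0$. Suppose that for every $v\in(0,1]$ we have $F(v)\leq B$ or $\int_0^{(1-\eps)v}\sys_0\leq B$. Then $F\leq B/\eps$ outside a subset of $(0,1]$ of measure at most $2\eps$.
\end{lem}

\begin{proof}
Let $v_1$ be the supremum of the speeds satisfying the second inequality, or $0$ if there are none. We have $F\leq B$ on $(v_1,1]$. By monotone convergence and Chebyshev's inequality, the part of $(0,(1-\eps)v_1)$ where $F>B/\eps$ has measure at most $\eps$. The remaining interval has length at most $\eps$.
\end{proof}

\subsection{Traps}

A cover $X$ is \textbf{planar} if it is diffeomorphic to an open subset of $S^2$, with which we then identify it. A loop $\gamma$ in $X$ has a winding number, which is a locally constant function $S^2\setminus\gamma\to\Z$, defined up to an additive constant. The difference between its values at two points is the intersection number of $\gamma$ with a path joining them.

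\begin{dfn}
An \textbf{$R$-trap} is a loop $\gamma$ in a planar cover $X$ such that $\ell(\gamma)\leq\eps R/4$, and such that $\gamma$ has pairwise distinct winding numbers at three points $p_1,p_2,p_3\in X$ with $\dist(p_i,\gamma)\geq R$.
\end{dfn}

\begin{prp}\label{p:trap}
If some planar cover contains an $R$-trap, then $\sys\leq13R/\eps$ outside a subset of $(0,1]$ of measure at most $2\eps$. If the cover is the universal one, the same is true for $\sys_0$.
\end{prp}

\begin{proof}
Moving each $p_i$ along a shortest path towards $\gamma$, we can assume that $\dist(p_i,\gamma)=R$.

\textit{Step 1: The trap cannot move away.} Let $H$ be an $R$-homotopy starting at $\gamma$. As long as $H$ has not met the points $p_i$, the winding numbers of $H_s$ at these points are pairwise distinct. We claim that $H_s$ then intersects $\gamma$. Otherwise, $H_s$ lies in a component $U$ of $S^2\setminus\gamma$. Since the $p_i$ lie in different components, two of them belong to the connected set $S^2\setminus U$, on which the winding number of $H_s$ is constant. This contradiction proves the claim. Consequently, $H_s$ lies in the closed $R/2$-neighbourhood $V$ of $\gamma$. The points $p_i$ are at distance at least $R/2$ from $V$, so by continuity all of this holds for every $s\in[0,1]$.

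The set $V$ is compact and $f\mu$ is exact on $X\setminus\{p_1\}$. Hence, $\varphi_H$ is bounded independently of $H$. Moreover, $H_s$ is not contained in an embedded disc avoiding the $p_i$, so its length is bounded away from zero. Thus, Lemma \ref{l:descent} applies to $\gamma$. By Lemma \ref{l:measure}, it is enough to show that, if $v\leq1$ and $G$ is an $R$-homotopy as in \eqref{e:descent}, then
\begin{equation}\label{e:goal}
\int_0^w\sys_0\leq13R,\qquad w:=(1-\eps)v.
\end{equation}

\textit{Step 2: Tying $G$ to $\gamma$.} Let $\sigma:[0,1]\to X$ be a smooth path from $p_1$ to $p_2$ of length at most $5R/2$. Let $G'$ be a smooth map which is $C^0$-close to $G$ and, together with its restriction to the boundary, transverse to $\sigma$. By Step 1, $G'$ misses the endpoints of $\sigma$. Hence,
\[
\big\{(s,t,r)\in[0,1]\times S^1\times[0,1]\ \big|\ G'(s,t)=\sigma(r)\big\}
\]
is a compact oriented one-manifold with boundary in $\{s=0\}\cup\{s=1\}$. The signed count of its boundary points in $\{s=0\}$ is the intersection number of $\gamma$ and $\sigma$, which is not zero. Therefore, it contains an arc $a\mapsto(s(a),t(a),r(a))$, $a\in[0,1]$, with $s(0)=0$ and $s(1)=1$. Adding two short geodesics to the portion of $\sigma$ between $r(0)$ and $r(a)$, we obtain a continuous family of paths $b_a$ from $\gamma(t(0))$ to $G(s(a),t(a))$ with $\ell(b_a)\leq3R$. The path $b_0$ is a short geodesic followed by its inverse.

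\textit{Step 3: Iteration.} Let $n:=\lceil13/\eps\rceil$, so that $13\leq\eps n\leq14$. We consider the loops
\[
c_a:=b_a\,\big(G_{s(a)}\big)^n\,b_a^{-1}\,\gamma^{-n},\qquad a\in[0,1],
\]
where $G_{s(a)}$ is based at $t(a)$ and $\gamma$ at $t(0)$. The loop $c_0$ contracts by cancellation, with no flux and without increasing the length. Running this contraction backwards and then following $c_a$, we get a homotopy starting at a constant loop, whose flux at $c_a$ is $n\varphi_G(s(a))$. By the first inequality in \eqref{e:descent},
\[
w\ell(c_a)+n\varphi_G(s(a))\leq v\big(2n\ell(\gamma)+6R\big)\leq13R.
\]
By the second one and $\ell(G_1)\leq R$,
\[
w\ell(c_1)+n\varphi_G(1)\leq v\big(2n\ell(\gamma)+6R-\eps nR\big)\leq v\big(6R-\tfrac12\eps nR\big)<0.
\]
Now \eqref{e:goal} follows from Proposition \ref{p:mp}.
\end{proof}

Traps will be found with the help of the following criterion.

\begin{lem}\label{l:criterion}
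Let $X$ be a planar cover and let $p_1,p_2,p_3\in X$. To a loop avoiding these points, associate the vector of its winding numbers in $\Z^3/\Z(1,1,1)\cong\Z^2$.
\begin{enumerate}[(a)]
\item If two loops $\alpha,\beta$ with a common base point have linearly independent vectors, then one of $\alpha,\beta,\alpha\beta,\alpha\beta^{-1}$ has pairwise distinct winding numbers at the $p_i$.
\item Let $\Omega\subset X$ be a connected finite graph or a connected compact smooth domain, whose diameter in $X$ is at most $\eps R/24$. If the $p_i$ lie in three different components of $S^2\setminus\Omega$ and $\dist(p_i,\Omega)\geq2R$, then $X$ contains an $R$-trap.
\end{enumerate}
\end{lem}

\begin{proof}
The vectors with two equal entries form three lines. The four vectors in (a) are pairwise independent, so each line contains at most one of them.

To prove (b), set $s:=\eps R/24$ and fix $x\in\Omega$. By Alexander duality, the vectors of the loops in $\Omega$ span $\Z^2$. We subdivide such a loop into arcs of length at most $s$ and join their endpoints to $x$ by shortest paths. This expresses its vector as a sum of vectors of loops based at $x$ of length at most $3s$. Hence, two loops of this kind have independent vectors, and (a) yields a loop through $x$ of length at most $6s=\eps R/4$ with distinct winding numbers. Its distance from the $p_i$ is at least $2R-3s\geq R$.
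\end{proof}

\subsection{Discs and annuli with small inradius}

The \textbf{inradius} of a compact Riemannian surface with boundary is the maximum of the distance to the boundary. In this subsection and the next, a \textbf{disc} is a compact Riemannian disc whose boundary is piecewise smooth with non-zero angles, together with an orientation-preserving local isometry to $M$. Annuli are understood in the same way and have smooth boundary.

Liokumovich, Nabutovsky and Rotman proved that the boundary of any smooth Riemannian disc $\Delta$ can be contracted inside $\Delta$, keeping any given boundary point fixed, through loops of length at most
\[
2\ell(\p\Delta)+686\sqrt{\area(\Delta)}+2\,\mathrm{diam}(\Delta),
\]
see \cite[Section 1]{LNR15}. We need the following consequence.

\begin{lem}\label{l:lnr}
Let $\Delta$ be a disc or an annulus with inradius at most $\rho$, and set $Q:=\ell(\p\Delta)+\sqrt{\area(\Delta)}+\rho$.
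\begin{enumerate}[(a)]
\item If $\Delta$ is a disc, its boundary can be contracted inside $\Delta$ by a based $700Q$-homotopy.
\item If $\Delta$ is an annulus, its boundary circles are joined by a simple arc of length at most $2\rho$, and by a $CQ$-homotopy inside $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
A disc has diameter at most $2\rho+\tfrac12\ell(\p\Delta)$. Thus, (a) follows from the quoted theorem after rounding off the corners. An annulus is connected and is covered by the closed $\rho$-neighbourhoods of its boundary circles $c_0$ and $c_1$. Hence, a shortest arc $b$ from $c_0$ to $c_1$ has length at most $2\rho$. Cutting along $b$, we get a disc with boundary $c_0\,b\,c_1^{-1}b^{-1}$. We deform $c_0$ into $(c_0\,b\,c_1^{-1}b^{-1})(b\,c_1b^{-1})$, contract the first factor by (a), and retract $b$.
\end{proof}

The next lemma allows us to deal with discs of large area. It is a variant of \cite[Theorem 6.1]{LNR15}, and its proof is a form of Gromov's filling argument \cite{Gro83}.

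\begin{lem}\label{l:cut}
Let $\Delta$ be a disc with inradius at most $\rho$. Let $\nu$ be a positive linear combination of the area measure of $\Delta$ and the length measure of $\p\Delta$. There is a path of length at most $3\rho$ which cuts $\Delta$ into finitely many discs, each of measure at most $\tfrac34\nu(\Delta)$.
\end{lem}

\begin{proof}
We normalise $\nu(\Delta)=1$ and triangulate $\Delta$ so that the edges have length at most $\rho/2$ and the triangles have measure less than $\tfrac14$. For every interior vertex $y$, we choose a path $\beta_y$ from $y$ to $\p\Delta$ of length at most $5\rho/4$, which meets $\p\Delta$ only at its endpoint. We take these paths in general position with respect to each other and to the edges. For a boundary vertex $y$, we let $\beta_y$ be constant. To an oriented interior edge $E$ from $y$ to $y'$, we associate the path $c_E:=\beta_y^{-1}E\,\beta_{y'}$, whose length is at most $3\rho$. The graph $c_E\cup\p\Delta$ is connected, so cutting along $c_E$ produces discs.

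Suppose that every $c_E$ leaves a piece of measure greater than $\tfrac34$. Let $n_E:\Delta\setminus c_E\to\Z$ be the locally constant function which vanishes on that piece and increases by one when $c_E$ is crossed from right to left. Reversing $E$ changes the sign of $n_E$. For boundary edges, we set $n_E:=0$. If $T$ is a triangle with positively oriented edges $E_1,E_2,E_3$, then
\[
n_{E_1}+n_{E_2}+n_{E_3}-\mathbf 1_T
\]
has no jumps, and so it is constant almost everywhere. It is supported in the union of four sets of measure less than $\tfrac14$, so the constant is zero. Summing over all triangles, we find $\sum_T\mathbf 1_T=0$ almost everywhere, which is absurd.
\end{proof}

We will use the coarea formula in the following form. Let $d$ be a $1$-Lipschitz function on a compact surface $Y$, and let $t\in\R$ and $r>0$. Choose a smooth function $u$ with $|u-d|<r$ and $|\nabla u|<2$. For a set of regular values $t'\in[t+r,t+3r]$ of positive measure, the curve $\Gamma:=\{u=t'\}$ satisfies
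\begin{equation}\label{e:coarea}
\ell(\Gamma)\leq\frac{\area(Y)}{r},\qquad\Gamma\subset\{t<d<t+4r\},
\end{equation}
and it separates $\{d\leq t\}$ from $\{d\geq t+4r\}$.

\begin{lem}\label{l:partition}
Let $Y$ be a smooth compact Riemannian disc or a Riemannian two-sphere, and let $s,\eta>0$. There are finitely many disjoint connected compact smooth domains $\Omega_j\subset Y$ of diameter at most $s$ such that
\[
\area\Big(Y\setminus\bigcup_j\Omega_j\Big)\leq\eta,\qquad\sum_j\ell(\p\Omega_j)\leq\ell(\p Y)+C\,\frac{\area(Y)}{s}+\eta.
\]
\end{lem}

\begin{proof}
The case of the sphere reduces to that of the disc by removing a tiny ball. We use a theorem of J{\o}rgensen and Lang \cite[Theorem 2 and Proposition 1]{JL22}, which builds on work of Fujiwara and Papasoglu \cite{FP21}. It provides a universal $c>0$ with the following property. For every $r>0$, a geodesic metric space which injects continuously into the plane is covered by three families of sets of diameter at most $cr$, such that different members of the same family are at distance at least $r$.

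We apply this to $Y$ with $r:=s/(c+1)$. For $k=1,2$, let $d_k$ be the distance to the union of the $k$-th family. By \eqref{e:coarea}, there is a curve $\Gamma_k$ of length at most $8\,\area(Y)/r$ separating $\{d_k=0\}$ from $\{d_k\geq r/2\}$. We can take $\Gamma_1$, $\Gamma_2$ and $\p Y$ in general position. A component of $Y\setminus(\Gamma_1\cup\Gamma_2)$ either lies in $\{d_1<r/2\}$, or lies in $\{d_2<r/2\}$, or is covered by the third family. Being connected, it lies in the $r/2$-neighbourhood of a single set of the covering, and its diameter is at most $s$. The total perimeter of the components is $\ell(\p Y)+2\ell(\Gamma_1)+2\ell(\Gamma_2)$. We obtain the $\Omega_j$ by shrinking the components slightly and rounding off their corners.
\end{proof}

\subsection{A linear isoperimetric inequality}

We now show that, in the absence of traps and of low mountain passes, the flux through a large disc is controlled by its perimeter and a small multiple of its area. For the application to surfaces of higher genus, it is essential that the coefficient of the perimeter is less than one.

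\begin{prp}\label{p:iso}
There is a universal constant $C_0>0$ with the following property. Let $X$ be the universal cover of $M$, let $R>0$, and set $P:=600R/\eps$. Suppose that
\begin{enumerate}[(i)]
\item $X$ contains no $R$-trap;
\item every $2100P$-homotopy $H$ in $M$ starting at a constant loop satisfies $|\varphi_H(1)|\leq(1-\eps)\ell(H_1)$.
\end{enumerate}
Let $Y=X$ if $M=S^2$, and let $Y\subset X$ be any smooth compact embedded disc otherwise. Then
\[
\Big|\int_Yf\mu\Big|\leq\Big(1-\frac\eps2\Big)\ell(\p Y)+C_0\,\frac{\area(Y)}{\eps R}.
\]
\end{prp}

\begin{proof}
\textit{Step 1: Every disc or annulus $\Delta$ with inradius at most $5R$ satisfies}
\begin{equation}\label{e:shallow}
\Big|\int_\Delta f\mu\Big|\leq\Big(1-\frac\eps2\Big)\ell(\p\Delta)+\frac{\area(\Delta)}{P}.
\end{equation}
For a disc with inradius at most $5R$, we set
\[
m(\Delta):=\frac{\ell(\p\Delta)}{P}+\frac{\area(\Delta)}{P^2}.
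\]
Let $q_k$ be the supremum of $|\int_\Delta f\mu|/(P\,m(\Delta))$ over all such discs with $m(\Delta)\leq(5/4)^k$. If $m(\Delta)\leq1$, then Lemma \ref{l:lnr}.(a) gives a $2100P$-homotopy inside $\Delta$ from a constant loop to $\p\Delta$. Its total flux is $\int_\Delta f\mu$, so (ii) yields $q_0\leq1-\eps$.

Suppose now that $(5/4)^k<m(\Delta)\leq(5/4)^{k+1}$ with $k\geq0$. We apply Lemma \ref{l:cut} to the measure that defines $m(\Delta)$. The resulting discs $\Delta_i$ have inradius at most $5R$, and the cut creates new boundary of total length at most $30R=\eps P/20$. Hence,
\[
m(\Delta_i)\leq\tfrac34m(\Delta)+\tfrac{\eps}{20}\leq\tfrac45m(\Delta),\qquad\sum_im(\Delta_i)\leq m(\Delta)+\tfrac{\eps}{20}.
\]
It follows that $q_{k+1}\leq q_k\big(1+\tfrac{\eps}{20}(\tfrac45)^k\big)$, and therefore $q_k\leq(1-\eps)\exp(\eps/4)\leq1-\eps/2$ for all $k$. This proves \eqref{e:shallow} for discs.

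If $\Delta$ is an annulus, we cut its connected $n$-fold cover along one lift of the arc in Lemma \ref{l:lnr}.(b). We get a disc with inradius at most $5R$, area $n\,\area(\Delta)$ and perimeter at most $n\ell(\p\Delta)+20R$. We apply \eqref{e:shallow} to this disc, divide by $n$ and let $n\to\infty$.

\textit{Step 2: Dividing $Y$ into discs and annuli.} If $X$ is a sphere of diameter at most $5R$, the proposition follows from \eqref{e:shallow} applied to the complement of a tiny ball. Thus, we assume that the diameter of $X$ is greater than $5R$, possibly infinite. Let $\Omega_j\subset Y$ be the domains of Lemma \ref{l:partition} for $s:=\eps R/24$ and some $\eta>0$. We call a component of $X\setminus\Omega_j$ \textbf{deep} if it contains a point at distance at least $2R$ from $\Omega_j$. There is at least one deep component by the assumption on the diameter. There are at most two by (i) and Lemma \ref{l:criterion}.(b). Let $\widehat\Omega_j$ be the union of $\Omega_j$ and the components that are not deep. This is a disc or an annulus contained in $Y$, its boundary is part of $\p\Omega_j$, and its inradius is at most $2R+s$.

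We claim that any two sets $\widehat\Omega_i$ and $\widehat\Omega_j$ are disjoint or nested. Let $U_i$ be the component of $X\setminus\Omega_i$ containing $\Omega_j$, and let $U_j$ be the component of $X\setminus\Omega_j$ containing $\Omega_i$. The set $X\setminus U_j$ is connected, contains $\Omega_j$ and misses $\Omega_i$. Hence, $X\setminus U_j\subset U_i$, and likewise $X\setminus U_i\subset U_j$. If $U_j$ is deep, then $\widehat\Omega_j\subset U_i$, and $U_i$ is either disjoint from $\widehat\Omega_i$ or contained in it. The case in which $U_i$ is deep is symmetric. Suppose finally that neither is deep. A point outside $U_i$ lies in $U_j$, so it is joined to $\Omega_j\subset U_i$ by a path of length less than $2R$, and this path meets $\Omega_i$. Then $X\setminus\Omega_i$ has no deep component, which is impossible. The claim follows.

The maximal sets among the $\widehat\Omega_j$ are therefore disjoint, and they cover $Y$ up to a set of area at most $\eta$. Summing \eqref{e:shallow} over them, we get
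\[
\Big|\int_Yf\mu\Big|\leq\Big(1-\frac\eps2\Big)\Big(\ell(\p Y)+C\,\frac{\area(Y)}{s}+\eta\Big)+\frac{\area(Y)}{P}+\eta\max|f|.
\]
We conclude by letting $\eta\to0$.
\end{proof}

\section{The proof of the global systolic inequalities}

Replacing $\eps$ with $\eps/2$, we see that it suffices to prove both theorems with an exceptional set of measure at most $2\eps$.

\subsection{The inequality in terms of the area}

In this subsection we prove Theorem \ref{t:area}. In higher genus a trap is always available. On the sphere and on the torus, we show that the surface can be swept out by short loops when there is no trap.

\subsubsection*{Proof of Theorem \ref{t:area} for $\gen\geq2$}

By the main theorem of Karam \cite{Kar14}, there are two loops $\alpha,\beta$ in $M$ with a common base point which generate a free subgroup of rank two of $\pi_1(M)$ and have length at most
\[
\lambda:=C\,\frac{\log\gen}{\sqrt\gen}\sqrt{\area(M)}.
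\]
The cover associated with this subgroup is a sphere with three punctures or a torus with one puncture. Since covers are complete, points close to a puncture are arbitrarily far from any given loop.

In the first case, we take $p_1,p_2,p_3$ close to the three punctures. The lifts of $\alpha$ and $\beta$ form a basis of the first homology, so Lemma \ref{l:criterion}.(a) gives a loop of length at most $2\lambda$ with distinct winding numbers.

In the second case, we pass to the cover associated with the commutator subgroup of $\langle\alpha,\beta\rangle$, which is diffeomorphic to $\R^2\setminus\Z^2$. By a theorem of Nielsen \cite{Nie17}, the commutators of any two bases of a free group of rank two are conjugate up to inversion. Hence, $[\alpha,\beta]$ is freely homotopic to a simple loop around the puncture. Its lift winds once around one lattice point and not at all around the others. The lift of $\alpha[\alpha,\beta]\alpha^{-1}$ does the same, with the same sign, around a different lattice point. Thus, the lift of $[\alpha,\beta]\,\alpha[\alpha,\beta]^{-1}\alpha^{-1}$ has winding numbers $1$, $-1$, $0$ near three lattice points, and its length is at most $10\lambda$.

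In both cases there is an $R$-trap with $R:=40\lambda/\eps$, and Proposition \ref{p:trap} finishes the proof.\qed

\subsubsection*{Proof of Theorem \ref{t:area} for $M=S^2$}

We set
\begin{equation}\label{e:scales}
\lambda:=\sqrt{\area(M)},\qquad R:=240\lambda/\eps,
\end{equation}
so that $10\lambda=\eps R/24$. By Proposition \ref{p:trap}, we can assume that $M$ contains no $R$-trap. We will cut $M$ along nested circles of length at most $\lambda$ into two discs and a chain of annuli, all with inradius at most $3R$. Lemma \ref{l:lnr} then gives a sweepout which is a $CR$-homotopy. By Corollary \ref{c:mp} we get $\int_0^1\sys_0\leq CR$, and the theorem follows from Chebyshev's inequality.

Let $z,z'$ be two points whose distance is the diameter $D$ of $M$, and let $\sigma$ be a shortest path between them. If $D<4\lambda$, we cut along any tiny circle. Otherwise, for every $j\geq0$ with $4(j+1)\lambda\leq D$, we apply \eqref{e:coarea} to $d:=\dist(z,\cdot)$ with $t=4j\lambda$ and $r=\lambda$. One component $c_j$ of the resulting curve separates $z$ from $z'$, and
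\[
\ell(c_j)\leq\lambda,\qquad c_j\subset\{4j\lambda<d<4(j+1)\lambda\}.
\]
Let $y$ be a point in one of the pieces into which the circles $c_j$ cut $M$, and let $\rho$ be its distance to the boundary of that piece.

If the piece is the disc containing $z$, every path from $y$ to $z'$ crosses $c_0$. Hence, $D\geq\rho+D-4\lambda$, so $\rho\leq4\lambda$. If it is the disc containing $z'$, the same argument with a path from $y$ to $z$ gives $\rho\leq8\lambda$.

Suppose that the piece is the annulus between $c_j$ and $c_{j+1}$, and that $\rho>3R$. Let $\Omega$ be the union of $c_j$, $c_{j+1}$ and a subarc of $\sigma$ joining them inside the annulus. The diameter of $\Omega$ is at most $10\lambda$, so $\dist(y,\Omega)\geq\rho-10\lambda\geq2R$. For $x\in\sigma\cap\Omega$, we have
\[
\dist(z,x)+\dist(x,z')=D\geq\dist(y,z)\geq\rho+\dist(z,x)-10\lambda.
\]
Therefore, $\dist(z',\Omega)\geq\rho-20\lambda\geq2R$. Exchanging the roles of $z$ and $z'$, we get $\dist(z,\Omega)\geq2R$. The points $y,z,z'$ lie in different components of $M\setminus\Omega$, so Lemma \ref{l:criterion}.(b) yields an $R$-trap. This contradiction shows that $\rho\leq3R$.\qed

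\subsubsection*{Proof of Theorem \ref{t:area} for $M=\T^2$}

Since $f_\avg=0$, we can write $f\mu=\di\theta$ on $M$. We keep the notation \eqref{e:scales}. By Loewner's inequality \cite{Pu52}, there is a non-contractible simple closed geodesic of length less than $2\lambda$. The associated cover $X$ is a cylinder, and by Proposition \ref{p:trap} we can assume that it contains no $R$-trap. We choose a thin collar of the geodesic, and we let $N\subset X$ be the annulus between two consecutive lifts of the collar. Its area is at most $\lambda^2$, and each of its boundary circles has length at most $2\lambda$.

Let $d$ be the distance in $N$ to one boundary circle, and let $\sigma$ be a shortest arc between the two. As for the sphere, \eqref{e:coarea} gives a separating circle of length at most $\lambda$ in each of the sets $\{4j\lambda<d<4(j+1)\lambda\}$ with $4(j+1)\lambda\leq\ell(\sigma)$. These circles cut $N$ into annuli. The boundary of each annulus, together with a subarc of $\sigma$ of length at most $8\lambda$, forms a connected graph of diameter at most $10\lambda$. The inradius of the annulus is at most $3R$. Indeed, otherwise Lemma \ref{l:criterion}.(b) would apply to this graph, a point of the annulus, and two points far out in the two ends of $X$.

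We cross the annuli by Lemma \ref{l:lnr}.(b), cross the collars by parallel circles, and extend by deck transformations. This yields a proper continuous map $S:\R\times S^1\to X$ with the following properties.
\begin{itemize}
\item The loops $S_r$ have length at most $L:=CR$, and their projections to $M$ are periodic in $r$.
\item The map $S$ sends a neighbourhood of $\{0\}\times S^1$ diffeomorphically onto an open set which has no other preimages.
\end{itemize}
Let $\gamma:=S_{r_0}$, where $r_0$ minimises the continuous periodic function $r\mapsto\int_{S_r}\theta$. We set $R':=4L/\eps$. As $\gamma$ is not contractible and $\theta$ is bounded, Lemma \ref{l:descent} applies to $\gamma$ and $R'$. Let $v\in(0,1]$ be a speed with $\sys(v)>R'$. We follow $S$ from $S_0$ to $\gamma$, and then the homotopy of Lemma \ref{l:descent}.(b). The result is an $R'$-homotopy $G$ with $G_0=S_0$ and
\begin{equation}\label{e:torus}
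\int_{G_1}\theta-\int_{S_r}\theta\leq\int_{G_1}\theta-\int_\gamma\theta\leq-v(R'-L),\qquad\forall\,r\in\R.
\end{equation}

We approximate $S$ and the path $q(s):=G(s,0)$ by smooth maps $S'$ and $q'$ which are transverse to each other, also at the endpoints, with $S'=S$ near $\{0\}\times S^1$ and $q'(0)=q(0)$. The set $\{(s,r,t)\mid q'(s)=S'(r,t)\}$ is a compact one-manifold with boundary in $\{s=0\}\cup\{s=1\}$, and $(0,0,0)$ is its only point in $\{s=0\}$. Hence, it contains an arc $a\mapsto(s(a),r(a),t(a))$ from $(0,0,0)$ to $\{s=1\}$. Let $b_a$ be the short geodesic from $q(s(a))$ to $S(r(a),t(a))$, and consider the loops
\[
G_{s(a)}\,b_a\,S_{r(a)}^{-1}\,b_a^{-1},\qquad a\in[0,1],
\]
where $S_{r(a)}$ is based at $t(a)$. The first of them is $S_0S_0^{-1}$, which contracts by cancellation. We thus obtain an $(R'+2L)$-homotopy starting at a constant loop. By \eqref{e:torus}, its total flux has absolute value at least
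\[
v(R'-L)>(1-\eps)v\,(R'+2L).
\]
Corollary \ref{c:mp} gives $\int_0^{(1-\eps)v}\sys_0\leq3R'$. By Lemma \ref{l:measure}, we have $\sys\leq3R'/\eps\leq C\eps^{-3}\lambda$ outside a set of measure at most $2\eps$.\qed

\subsection{The inequality in terms of the average length}

In this subsection we prove Theorem \ref{t:avg}. Its main part is the following estimate.

\begin{prp}\label{p:flux}
If $f_\avg>0$ and $K_f\geq0$, then $\sys_0\leq C\eps^{-4}/f_\avg$ outside a subset of $(0,1]$ of measure at most $2\eps$.
\end{prp}

\begin{proof}
We set $R:=3C_0\eps^{-2}/f_\avg$ and claim that one of the hypotheses (i) and (ii) of Proposition \ref{p:iso} fails. Suppose that both hold. Then every admissible $Y$ satisfies
\begin{equation}\label{e:contr}
\int_Yf\mu\leq\Big(1-\frac\eps2\Big)\ell(\p Y)+\frac\eps3f_\avg\,\area(Y).
\end{equation}
For $M=S^2$ we have $Y=M$, and this is absurd.

For $M\neq S^2$ we average over conformal discs, in the manner of Loewner and Katok \cite{Kat82}. A conformal argument was used in the magnetic setting by Paternain \cite{Pat09}. We write $g=\psi^2g_0$, where $g_0$ has constant curvature $K_0=2\pi\chi(M)/\area(M)\leq0$ and the same area as $g$. Let $\mu_0$ be the area form of $g_0$. By the Cauchy-Schwarz inequality, the $\mu_0$-average of $\psi$ is at most one. For $y\in M$, let $Y_y$ be the $g_0$-ball of radius $r$ around a lift of $y$ to the universal cover. We denote its $g_0$-area and $g_0$-perimeter by $A_0(r)$ and $L_0(r)$. The geodesic flow of $g_0$ preserves the Liouville measure. Hence, using polar coordinates, we see that the $\mu_0$-averages in $y$ of
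\[
\int_{Y_y}f\mu,\qquad\area(Y_y),\qquad\ell(\p Y_y)
\]
are equal to $f_\avg A_0(r)$, equal to $A_0(r)$, and at most $L_0(r)$, respectively. As $r\to\infty$, the ratio $L_0(r)/A_0(r)$ tends to $\sqrt{-K_0}$, and this is at most $f_\avg$ because $K_f\geq0$. Averaging \eqref{e:contr} and passing to the limit, we obtain $f_\avg\leq(1-\tfrac\eps2+\tfrac\eps3)f_\avg$. This contradiction proves the claim.

If (i) fails, Proposition \ref{p:trap} gives $\sys_0\leq13R/\eps$ outside a set of measure at most $2\eps$. If (ii) fails, Corollary \ref{c:mp} gives $\int_0^{1-\eps}\sys_0\leq CR/\eps$, so that $\sys_0\leq CR/\eps^2$ outside a set of measure at most $2\eps$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{t:avg} for $M\neq S^2$}

Here $f_\avg>0$ and $0\leq K_f\leq f_\avg^2$. Thus, $\bar\ell(f)\geq\pi/f_\avg$, and the theorem follows from Proposition \ref{p:flux}.\qed

\subsubsection*{Proof of Theorem \ref{t:avg} for $M=S^2$}

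Here $\sys_0=\sys$ and $\sqrt{K_f}\leq f_\avg+2\sqrt{\pi/\area(M)}$. Therefore,
\[
\bar\ell(f)\geq\frac12\min\Big\{\frac{1}{f_\avg},\sqrt{\area(M)}\Big\},
\]
with the convention $1/0=\infty$. We apply Proposition \ref{p:flux} if the first term realises the minimum, and Theorem \ref{t:area} if the second one does.\qed

\appendix

\section{Length estimate for mountain-pass orbits}\label{s:appendix}

\begin{proof}[Proof of Proposition \ref{p:mp}]
We project $H$ to $M$ and first turn it into a continuous path in $\Lambda M$. Let $\eta>0$. For large $n$, we replace $H_s$ by the geodesic polygon with vertices $H(s,i/n)$. If its sides have lengths $\ell_i$, we run through the $i$-th side in a time proportional to $\ell_i+\eta/n$. The new path is continuous in $\Lambda M$ and satisfies $e\leq\ell(H_s)+\eta$. As $n\to\infty$, its flux converges uniformly to $\varphi_H$, because the lengths are bounded and the arcs of $H_s$ between consecutive vertices have uniformly small diameter. Constant loops and the degree of a sweepout are unchanged. Hence, it is enough to prove the proposition for a path $H$ in $\Lambda M$, with $e$ in place of $\ell$.

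Let $\mathcal P$ be the set of paths in $\Lambda M$ homotopic to $H$ with fixed endpoints. For $v\in(0,w]$ and $u\in\mathcal P$, we set
\[
\mathcal A_v(u,s):=v\,e(u_s)+\varphi_u(s),\qquad W(v):=\inf_{u\in\mathcal P}\max_{s\in[0,1]}\mathcal A_v(u,s).
\]
The function $W$ is non-decreasing, and $\mathcal A_v(u,s)\leq0$ for $s=0,1$. We will show that $W>0$, and that $\sys_0(v)\leq W'(v)$ wherever $W$ is differentiable. This gives $\int_0^w\sys_0\leq W(w)$, which implies the proposition.

We fix $v\in(0,w)$. A short loop bounds a small geodesic cone, whose area is at most quadratic in the length of the loop. Hence, there is $\delta>0$ such that a path $u$ contained in $\{e\leq\delta\}$ is not a sweepout and satisfies
\begin{equation}\label{e:small}
|\varphi_u(1)|\leq\tfrac v4\big(e(u_0)+e(u_1)\big).
\end{equation}
By the hypothesis on $H$, every $u\in\mathcal P$ must leave $\{e\leq\delta\}$. At the first time when $e=\delta$, its action is at least $\tfrac34v\delta$. Therefore, $W(v)\geq\tfrac34v\delta>0$.

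Suppose now that $W'(v)$ exists and that $W'(v)<B'<B<\sys_0(v)$. For small $h>0$, we choose $u\in\mathcal P$ with $\max_s\mathcal A_{v+h}(u,s)\leq W(v+h)+h^2$. If $h$ is small enough, then $W(v+h)-W(v)+2h^2\leq B'h<\tfrac14v\delta$. In particular,
\begin{equation}\label{e:max}
\max_s\mathcal A_v(u,s)\leq W(v)+B'h.
\end{equation}
Let $I$ be the set of $s\in[0,1]$ with $\mathcal A_v(u,s)\geq W(v)-h^2$. We claim that
\begin{equation}\label{e:window}
\tfrac15\delta\leq e(u_s)\leq B',\qquad\forall\,s\in I.
\end{equation}
The upper bound follows from $h\,e(u_s)=\mathcal A_{v+h}(u,s)-\mathcal A_v(u,s)\leq B'h$. For the lower bound, suppose that $s\in I$ and $e(u_s)<\delta/5$. If $e<\delta$ on $[0,s]$, then \eqref{e:small} gives $\mathcal A_v(u,s)\leq\tfrac14v\delta<W(v)-h^2$, a contradiction. Otherwise, let $s_0<s$ be the last time at which $e=\delta$. Then \eqref{e:small} gives $\mathcal A_v(u,s_0)\geq\mathcal A_v(u,s)+\tfrac12v\delta$, which contradicts \eqref{e:max}. This proves \eqref{e:window}.

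Since $B<\sys_0(v)$, Lemma \ref{l:ps} gives $\kappa>0$ such that $|\mathfrak a_v|\geq\kappa$ on the contractible loops with $\delta/10\leq e\leq B$. We multiply $-\mathfrak a_v^\sharp/|\mathfrak a_v|$ by a cut-off function of $e$ which is supported in $(\delta/10,B)$ and equals one on $[3\delta/20,(B+B')/2]$. The resulting flow on the contractible loops is complete and does not increase the action. Let $t_0:=\min\{\delta/20,(B-B')/2\}$. We move each loop $u_s$ along the flow for a non-negative time which depends continuously on $s$, equals $t_0$ on $I$ and vanishes at $s=0,1$. This produces another path in $\mathcal P$. Since $e$ is $1$-Lipschitz, \eqref{e:window} shows that the action drops by at least $\kappa t_0$ for $s\in I$. Thus, the maximal action along the new path is at most
\[
\max\big\{W(v)-h^2,\ W(v)+B'h-\kappa t_0\big\}.
\]
As $\kappa$ and $t_0$ do not depend on $h$, this is less than $W(v)$ for small $h$. The contradiction shows that $\sys_0(v)\leq W'(v)$.
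\end{proof}

\end{document}
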